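# Strongly convergent continued fractions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a memoryless continued fraction algorithm, given by finitely many nonnegative unimodular matrices, which is strongly convergent almost everywhere. Its approximation exponent can be made arbitrarily close to Dirichlet's exponent $1+1/d$. Strong convergence can also be obtained using subtractions alone. As an application, almost every translation of the $d$-dimensional torus has a natural coding of linear complexity in which every word has bounded discrepancy.

## §0. Introduction

This paper is about extending the Euclidean algorithm to more than two numbers without losing its power of approximation.

The setting is the following. A continued fraction algorithm attaches to a positive vector $x\in\mathbb R^{d+1}$ a sequence of bases of $\mathbb Z^{d+1}$, spanning nested cones around $x$. The classical algorithms of Jacobi–Perron, Brun and Selmer (see [Schweiger]) are *memoryless*: each step depends only on the coordinates of $x$ in the current basis. An algorithm is *strongly convergent* at $x$ if the distances from the basis vectors to the line $\mathbb Rx$ tend to $0$. Is there, for every $d$, a memoryless algorithm which is strongly convergent almost everywhere?

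Lagarias [Lagarias1] expressed the quality of approximation of such algorithms through their first two Lyapunov exponents. Strong convergence almost everywhere holds for the classical algorithms when $d=2$ ([F-I-K-O], [B-G], [B-S-T1]). Computer-assisted proofs cover the algorithms of Brun and Selmer for $d=3$ ([Hardcastle], [B-S-T1]). We know of no proved example for $d\ge4$, and the experiments in [B-S-T1] indicate that all the classical algorithms fail in high dimension. The exception, the Arnoux–Rauzy algorithm, is defined only on a null set. Good approximations in every dimension are produced by the methods of [F-F], [Lagarias2] and [K-L-M], but these do not iterate a map of the simplex given by nonnegative matrices.

The question also matters for the program, begun in [Rauzy] and [A-R], of coding toral translations as Sturmian sequences code rotations of the circle. Almost every translation of $\mathbb T^2$ has a natural coding of linear complexity ([B-S-T2], [PF-N]). Natural codings of almost all translations of $\mathbb T^3$, without a linear complexity bound, are given in [B-S-T2]. The method requires an exponentially convergent algorithm as its input.

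We answer the question affirmatively. The results are stated in §1. In §2 we construct the matrices, by moving the vertices of a fine grid to rational points of small height and resolving the resulting cones. In §3 we estimate the Lyapunov exponents. In §4 we finish the proof, give a second construction which uses only subtractions, and obtain the codings in all dimensions.

## §1. Statement of the results

Fix $d\ge2$ and put $n=d+1$. We write $|v|$ for the $\ell^1$ norm of a vector, and call it the *height* when $v$ is integral. For a matrix $M$, $\|M\|$ is the largest norm of a column. Let
$$\Delta=\{x\in\mathbb R^n_{\ge0}:|x|=1\},$$
with normalized Lebesgue measure $m$.

A *frame* is a matrix $V$ with $n$ rows, nonnegative integer entries and linearly independent columns. It is *unimodular* if it is square and $\det V=\pm1$. We denote by $\Delta(V)$ the simplex with vertices $v/|v|$, where $v$ runs over the columns of $V$. A family of frames *tiles* a set if their simplices have that set as union and have disjoint interiors.

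An *algorithm* is a finite set $\mathcal M$ of unimodular frames tiling $\Delta$. For $x\in\Delta$ let $M(x)\in\mathcal M$ be the frame whose simplex contains $x$, with ties broken by a fixed order. Put
$$Tx=\frac{M(x)^{-1}x}{|M(x)^{-1}x|},\qquad M_k(x)=M(x)M(Tx)\cdots M(T^{k-1}x).$$
The columns of $M_k(x)$ are the *convergents* of $x$. Given an ergodic invariant probability measure, $\lambda_1\ge\dots\ge\lambda_n$ denote the Lyapunov exponents of these products.

**Theorem 1.1.** *For every $d\ge2$ and every $\varepsilon\in(0,1/d)$ there is an algorithm with the following properties.*

1. *For every $x\in\Delta$, the simplices $\Delta(M_k(x))$ shrink to $x$.*
2. *The map $T$ preserves an ergodic probability measure $\nu$ equivalent to $m$.*
3. *We have $\lambda_1>0$ and $\lambda_2\le-(1/d-\varepsilon)\lambda_1$.*
4. *For almost every $x$, the heights of all columns $v$ of $M_k(x)$ grow exponentially in $k$, and for all large $k$ these columns satisfy*
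$$\Big|x-\frac v{|v|}\Big|\le|v|^{-1-1/d+\varepsilon}.$$

The number $1/d$ cannot be increased in (3), since the exponents add up to $0$. It cannot be increased in (4) either, by the Borel–Cantelli lemma. An exceptional set is unavoidable: if $x$ lies in a rational hyperplane, every basis has a vector outside that hyperplane, and such vectors stay away from $\mathbb Rx$.

We call an algorithm *subtractive* if each of its matrices is a product of permutation matrices and elementary matrices $I+E_{ij}$, $i\ne j$. A step then consists of finitely many subtractions of one coordinate from another, as in Euclid's algorithm.

**Theorem 1.2.** *For every $d\ge2$ there is a subtractive algorithm which satisfies (1)–(4) for some $\varepsilon<1/d$. In particular, it is strongly convergent almost everywhere.*

For the application we use the notion of *bounded natural coding* from [B-S-T2]. Such a coding records the itineraries of a translation of $\mathbb T^d$ through finitely many pieces of a bounded fundamental domain. Each piece is the closure of its interior, has null boundary, and is moved by a single translation of $\mathbb R^d$.

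**Theorem 1.3.** *For every $d\ge2$ there is a constant $C$ such that almost every translation of $\mathbb T^d$ has a bounded natural coding on $d+1$ letters with the following properties.*

1. *Its language has at most $Cs$ words of length $s$, for every $s\ge1$.*
2. *For every word $w$ there are constants $f_w,C_w$ such that, in every word of length $s$ of the language, the number of occurrences of $w$ differs from $f_ws$ by at most $C_w$.*

Our algorithms have very many branches, and we make no attempt to optimize $C$. We do not know whether subtractive algorithms can achieve every $\varepsilon>0$.

## §2. Construction of the tiling

One matrix of the algorithm will be the Arnoux–Rauzy matrix $P$, defined by
$$Pe_1=e_1,\qquad Pe_j=e_j+e_1\quad(j\ge2).$$
Its simplex is $\{x_1\ge1/2\}$. In this section we tile the remaining region
$$R=\{x\in\Delta:x_1\le1/2\}.$$
Most of $R$ will be covered by frames of nearly optimal quality. The other frames will be subject only to a bound on their size and a condition on their shape.

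### §2.1. Volumes and errors

For a square frame $M$, the map $\psi_M(y)=My/|My|$ sends $\Delta$ onto $\Delta(M)$. We will use the standard formulas
$$\operatorname{Jac}\psi_M(y)=\frac{|\det M|}{|My|^n},\qquad m(\Delta(M))=\frac{|\det M|}{\prod_j|Me_j|}.\tag{2.1}$$

For $x\in\Delta$, the *error* $e(v,x)=\min_{t\in\mathbb R}|v-tx|$ is a seminorm in $v$. If $v\ge0$, summing coordinates gives $\big||v|-t\big|\le|v-tx|$. Hence
$$e(v,x)\le\big|v-|v|x\big|\le2e(v,x).\tag{2.2}$$
For a frame $V$, put
$$\rho(V)=\max_j\ \max_{x\in\Delta(V)}e(Ve_j,x).$$
Then $\rho(V)\le\|V\|$ and $\rho(V)\le\|V\|\operatorname{diam}\Delta(V)$.

**Lemma 2.1.** *For square frames, $\rho(MM')\le\rho(M)\rho(M')$. Moreover, $\rho(P^k)\le2$ for all $k\ge0$.*

*Proof.* Let $x=\psi_M(y)$ with $y\in\Delta(M')$. Write $M'e_j=ty+u$ with $|u|\le\rho(M')$. Then $e(MM'e_j,x)=e(Mu,x)\le|u|\rho(M)$.

The second assertion is clear for $k=0$. For $k\ge1$ and $x\in\Delta(P^k)$ we have $x_1\ge k(x_2+\dots+x_n)$. So $|e_j+ke_1-(k/x_1)x|\le2$ for $j\ge2$, while $e(e_1,x)\le1$. ∎

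### §2.2. Two ways to subdivide

The first is the usual resolution of a simplicial cone, with a bound on the heights; compare [B-vT]. Our tilings need not be face-to-face, so each simplex can be treated separately. Put $\kappa=2n\log n$.

**Lemma 2.2.** *If $V$ is a square frame with $|\det V|=D$, then $\Delta(V)$ is tiled by finitely many unimodular frames of norm at most $D^\kappa\|V\|$.*

*Proof.* Suppose $D>1$, and let $v_1,\dots,v_n$ be the columns of $V$. The group $\mathbb Z^n/V\mathbb Z^n$ has an element of some prime order $p$. It is represented by $\sum(a_j/p)v_j$, where the integers $a_j$ are not all divisible by $p$.

For each $j$, fewer than $p/(2n)$ values $t\in\{1,\dots,p-1\}$ make the fractional part of $ta_j/p$ exceed $1-1/(2n)$. Altogether fewer than $p/2\le p-1$ values are excluded. So there is a nonzero integer vector
$$w=\sum\theta_jv_j,\qquad0\le\theta_j\le1-\frac1{2n}.$$
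For each $j$ with $\theta_j>0$, replace $v_j$ by $w$. The resulting frames tile $\Delta(V)$. They have norm at most $n\|V\|$ and absolute determinant $\theta_jD\le e^{-1/(2n)}D$.

Repeat the operation on each frame that is not unimodular. The determinants are nonzero integers, so every branch stops after at most $2n\log D$ steps. The norm grows by at most $n^{2n\log D}=D^\kappa$. ∎

To *bisect* a frame at two columns $v,v'$ is to replace it by two frames: one with $v+v'$ in place of $v$, the other with $v+v'$ in place of $v'$. These tile the original simplex, and unimodularity is preserved.

**Lemma 2.3.** *A unimodular frame $V$ can be cut by finitely many bisections into frames $G$ such that $\|G\|\le\|V\|$ and, after reordering the columns, $\|G\|\le2|Ge_j|$ for all $j\ge2$.*

*Proof.* Bisect whenever two columns have heights adding up to at most $\|V\|$. Along each branch the sum of the heights increases and is bounded by $n\|V\|$, so the process stops. In a final frame at most one column has height $\le\|V\|/2$. Put a shortest column first. ∎

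### §2.3. Moving the grid

**Definition.** A finite set $\mathcal G$ of unimodular frames tiling $R$ is *admissible* if every $G\in\mathcal G$ satisfies
$$\|G\|\le2|Ge_j|\quad(j\ge2),\qquad\operatorname{diam}\Delta(G)\le\frac1{4n}.$$

**Proposition 2.4.** *Fix $\eta>0$. For all large $Q$ there are an admissible set $\mathcal G$ and a subset $\mathcal G_0$ such that:*

1. *$\|G\|\le Q^{1+\eta}$ and $\rho(G)\le Q^{-1/d+\eta}$ for $G\in\mathcal G_0$;*
2. *$\|G\|\le Q^{2\kappa+2}$ and $\operatorname{diam}\Delta(G)=O(1/Q)$ for all $G\in\mathcal G$;*
3. *$\sum_{G\notin\mathcal G_0}m(\Delta(G))\to0$ as $Q\to\infty$.*

*Proof.* Implied constants depend only on $d$. Choose $\delta\in(0,1/d)$ with $(d\kappa+1)\delta<\eta$. Let $N$ be the least even integer with $N\ge Q^{1+1/d-\delta}$.

The hyperplanes $x_i+\dots+x_j\in\frac1N\mathbb Z$ cut out the standard edgewise triangulation of $\Delta$. Since $N$ is even, it restricts to a triangulation of $R$. Its vertices lie in $\frac1N\mathbb Z^n$. Up to translation and scaling by $N$, its simplices have finitely many shapes, independent of $N$.

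There is $c\in(0,1)$, depending only on $d$, such that moving the interior vertices of $R$ by at most $c/N$ gives another triangulation of $R$. To see this, interpolate the displacements affinely and extend them by zero outside $R$. For small $c$ the resulting map $g$ has Lipschitz constant less than $1$. So $\mathrm{id}+g$ is a homeomorphism of the affine hull of $\Delta$ which fixes the complement of $R$.

Call an interior vertex $z$ *good* if there is an integer vector $v\ge0$ with $1\le|v|\le Q$ and $\big|z-v/|v|\big|\le c/N$. We claim that most vertices are good. By Dirichlet's theorem, for every $x\in\Delta$ there are integers $1\le q\le Q$ and $p_1,\dots,p_d$ such that
$$|qx_i-p_i|\le Q^{-1/d}\qquad(1\le i\le d).\tag{2.3}$$
Put $q_0=4dNQ^{-1/d}/c$. Let $E$ be the set of $x$ for which (2.3) has a solution with $1\le q<q_0$. Each $q$ contributes measure $O(1/Q)$, so
$$m(E)=O(q_0/Q)=O(Q^{-\delta}).$$

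Suppose that some $x\notin E$ is within $c/(2N)$ of an interior vertex $z$. The vector $v=(p_1,\dots,p_d,q-\sum p_i)$ then satisfies
$$|x-v/q|\le2dQ^{-1/d}/q_0=c/(2N).$$
All coordinates of $z$ are at least $1/N$. Hence $v$ is positive, $|v|=q$, and $z$ is good.

Thus the balls of radius $c/(2N)$ about the remaining interior vertices lie in $E$. They are disjoint, so there are $O(N^dQ^{-\delta})$ of them. There are also $O(N^{d-1})$ boundary vertices.

Move each good vertex to the corresponding point $v/|v|$, and represent it by $v$. Represent every other vertex $z$ by $Nz$. We obtain a tiling of $R$ by square frames $V$ with $\|V\|\le N$, whose simplices have diameter $O(1/N)$ and measure $O(N^{-d})$. Call $V$ good if all its vertices are good. Each vertex belongs to boundedly many simplices, so the frames that are not good cover measure $O(Q^{-\delta}+1/N)$.

By (2.1), $|\det V|=O(N^{-d}\|V\|^{d+1})$. This is $O(N)$ in all cases, and $O(Q^{d\delta})$ if $V$ is good. Apply Lemma 2.2 and then Lemma 2.3. Let $\mathcal G$ be the resulting set, and let $\mathcal G_0$ consist of the pieces of good frames. For $G\in\mathcal G_0$,
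$$\|G\|=O(Q^{1+d\kappa\delta}),\qquad\rho(G)=O(\|G\|/N)=O(Q^{-1/d+(d\kappa+1)\delta}).$$
For every $G$ we have $\|G\|=O(N^{\kappa+1})$. Since $Q\le N=O(Q^{3/2})$, all the assertions follow for large $Q$. ∎

## §3. Computation of the exponents

Let $\mathcal G$ be any admissible set. Suppose that $\rho(G)\le\vartheta<1$ and $\|G\|\le\Theta$ on a nonempty subset $\mathcal G_0$. We measure the remaining frames by
$$\beta=2\cdot8^n\sum_{G\notin\mathcal G_0}m(\Delta(G)),\qquad B=2\cdot8^n\sum_{G\notin\mathcal G_0}m(\Delta(G))\log\|G\|,$$
and we put
$$\Lambda^-=(1-\beta)\log(1/\vartheta)-B-\log2,\qquad\Lambda^+=\log\Theta+B+1.$$

**Proposition 3.1.** *Suppose $\Lambda^->0$. Then the algorithm $\mathcal M=\{P\}\cup\mathcal G$ satisfies (1)–(4) of Theorem 1.1 whenever $0<1/d-\varepsilon<\Lambda^-/\Lambda^+$.*

This section proves the proposition. The main point is that the frames outside $\mathcal G_0$ are rarely used, whatever the past of the orbit. Put $H=\max_{M\in\mathcal M}\|M\|\ge2$.

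### §3.1. Heights

A *block* is a product $P^kG$ with $k\ge0$ and $G\in\mathcal G$.

**Lemma 3.2.** *Every product $M$ of elements of $\mathcal M$ satisfies*
$$\|M\|\le4|Me_j|\quad(j\ge2),\qquad\|M\|/8\le|My|\le\|M\|\quad(y\in R).$$
*If $M$ is a product of blocks, then also $\|M\|\le2H|Me_j|$ for all $j$.*

*Proof.* The first inequality implies the bounds on $|My|$, because $y_2+\dots+y_n\ge1/2$ on $R$. We argue by induction, starting from the identity matrix.

Passing from $M$ to $MP$ adds $|Me_1|$ to the height of every column except the first. This preserves the first inequality.

Now let $G\in\mathcal G$. On $\Delta(G)$ the function $|My|$ varies by at most $\|M\|/(4n)\le\|M\|/8$, hence by a factor of at most $2$. So the ratios between the column heights of $MG$ are at most twice the corresponding ratios for $G$. Both assertions for $MG$ follow. ∎

We can now prove (1). For each block $A=P^kG$ there is an index $i$ with $y_i\ge1/(2n)$ throughout $\Delta(A)$. For $k\ge1$ take $i=1$, and for $k=0$ use the bound on the diameter.

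Let $W$ be a product of blocks. For $y\in\Delta(A)$, the $i$-th barycentric coordinate of $\psi_W(y)$ in $\Delta(W)$ is
$$\frac{|We_i|\,y_i}{|Wy|}\ge\frac1{4nH}.$$
Therefore $\Delta(WA)$ lies in a homothetic copy of $\Delta(W)$ with ratio $1-1/(4nH)$. This proves (1) when the expansion of $x$ contains infinitely many blocks. Otherwise $M_k(x)=WP^i$ with $W$ fixed and $i\to\infty$, and the simplices $\Delta(P^i)$ shrink to a point.

### §3.2. The invariant measure

The blocks tile $\Delta$ up to a null set. For $x\in\Delta(P^kG)$ write $k(x)=k$, $G(x)=G$ and $Sx=T^{k+1}x$. Let $W_r(x)$ be the product of the first $r$ blocks of $x$. We follow the classical argument of [Rényi].

By (2.1), the measure $S^r_*m$ has density $\sum_W|Wy|^{-n}$, where $W$ runs over the products of $r$ blocks. By Lemma 3.2 each term varies by a factor of at most $(2H)^n$. So the density lies between $(2H)^{-n}$ and $(2H)^n$. A weak-$*$ limit point in $L^\infty$ of the Cesàro averages of these densities gives an $S$-invariant probability measure $\mu$ with the same bounds.

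If $Z=S^{-1}Z$ and $m(Z)>0$, the same estimate gives
$$m(Z\cap\Delta(W))\ge(2H)^{-n}m(Z)\,m(\Delta(W))$$
for every product of blocks $W$. The simplices $\Delta(W)$ generate the Borel sets modulo null sets, by §3.1. Martingale convergence gives $m(Z)=1$, so $\mu$ is ergodic.

We have $m\{k(x)\ge K\}=m(\Delta(P^K))=(K+1)^{-d}$. As $d\ge2$, the mean block length $\tau=\int(k+1)\,d\mu$ is finite. The formula
$$\nu(Z)=\frac1\tau\int\sum_{i=0}^{k(x)}\mathbf 1_Z(T^ix)\,d\mu(x)$$
defines a $T$-invariant probability measure equivalent to $m$. It is ergodic, because $T$-invariant sets are $S$-invariant. This proves (2).

We also need an estimate that does not involve $H$. For $M=WP^k$, Lemma 3.2 shows that the Jacobian of $\psi_M$ varies on $R$ by a factor of at most $8^n$. Since $m(R)\ge1/2$,
$$m(\Delta(MG))\le2\cdot8^n\,m(\Delta(G))\,m(\psi_M(R)).$$
Sum this over all $k$ and all products $W$ of $r$ blocks, and then pass to the limit defining $\mu$. We obtain
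$$m\{G(S^rx)=G\}\le2\cdot8^nm(\Delta(G)),\qquad\mu\{G(x)=G\}\le2\cdot8^nm(\Delta(G)).\tag{3.1}$$

### §3.3. Decay of errors and growth of heights

By (3.1) and the bound $\rho(G)\le\|G\|$,
$$\int\log\big(2\rho(G(x))\big)\,d\mu\le-\Lambda^-.$$
Write $M_k(x)=W_r(x)P^i$. For almost every $x$ we have $k/r\to\tau$. Lemma 2.1 and the ergodic theorem therefore give
$$\limsup_{k\to\infty}\frac1k\log\rho(M_k(x))\le-\frac{\Lambda^-}\tau.\tag{3.2}$$

To bound the heights we estimate the effect of a run of $P$'s, in the manner of [Kerckhoff]. Fix a product $W$ of $r$ blocks, with column heights $q_j$. Conditionally on $x\in\Delta(W)$, the probability that $k(S^rx)\ge K$ is
$$\frac{m(\Delta(WP^K))}{m(\Delta(W))}=\prod_{j\ge2}\frac{q_j}{q_j+Kq_1}\le\Big(1+\frac{Kq_1}{\|W\|}\Big)^{-d}.$$
Also $\|WP^K\|\le\|W\|+Kq_1$. So, for $t\ge1$, the run multiplies the norm by at least $t$ with probability at most $t^{-d}$. Its expected contribution to the logarithm of the norm is thus at most $1/d\le1$. By (3.1), the following factor from $\mathcal G$ contributes at most $\log\Theta+B$ on average. Hence
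$$\int\log\|W_r(x)\|\,dm\le r\Lambda^+.$$
Since $\frac1r\log\|W_r(x)\|\to\tau\lambda_1$ almost everywhere, Fatou's lemma gives
$$\tau\lambda_1\le\Lambda^+.\tag{3.3}$$

If a row vector $f$ satisfies $fx=0$, then $\|fM_k(x)\|_\infty\le\rho(M_k(x))\|f\|_\infty$. Such vectors form a hyperplane, so (3.2) gives $\lambda_2\le-\Lambda^-/\tau<0$. The exponents add up to zero, so $\lambda_1>0$. By (3.3),
$$\lambda_2\le-\frac{\Lambda^-}\tau\le-\frac{\Lambda^-}{\Lambda^+}\lambda_1,$$
which proves (3).

Finally, every column $v$ of $M_k(x)=W_r(x)P^i$ satisfies $\|W_r(x)\|/(2H)\le|v|\le\|M_k(x)\|$. Thus $|v|=e^{(\lambda_1+o(1))k}$. By (2.2), (3.2) and (3.3),
$$\big|v-|v|x\big|\le|v|^{-\Lambda^-/\Lambda^++o(1)}.$$
This proves (4), and Proposition 3.1. ∎

## §4. Conclusion of the proof, and two complements

Take the sets given by Proposition 2.4, with $\eta<1/d$, $\vartheta=Q^{-1/d+\eta}$ and $\Theta=Q^{1+\eta}$. As $Q\to\infty$ we have $\beta\to0$ and $B\le(2\kappa+2)\beta\log Q$. Therefore
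$$\frac{\Lambda^-}{\Lambda^+}\longrightarrow\frac{1/d-\eta}{1+\eta}.$$
The limit exceeds $1/d-\varepsilon$ for small $\eta$. Theorem 1.1 now follows from Proposition 3.1. ∎

### §4.1. Subtractive algorithms

For Theorem 1.2 we must construct $\mathcal G$ by bisections alone. We use a recursion on the dimension, an idea that goes back to [F-F]. Put $K_p=6^{p-1}$.

**Lemma 4.1.** *Let $V$ be a frame with $p$ columns, and let $\gamma>0$. Finitely many bisections cut $V$ into frames of two kinds, regular and exceptional, such that:*

1. *every regular frame $U$ satisfies $\rho(U)\le\gamma$ and $\|U\|\le K_p|Ue_j|$ for all $j$;*
2. *$\sum m_V(\Delta(U))(1+\log\|U\|)\le\gamma$, where the sum is over the exceptional frames and $m_V$ is normalized Lebesgue measure on $\Delta(V)$.*

*Proof.* For $p=1$ the frame $V$ is regular. Let $p\ge2$. We describe a *round*, which acts on a frame with a marked column $w$ and depends on a small $\delta>0$. It produces exceptional frames and new marked frames. At the start we mark a shortest column of $V$.

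*First step: the facet opposite $w$.* Apply the induction hypothesis, with parameter $\delta$, to the unmarked columns, and keep $w$ throughout. Frames arising from exceptional frames of the facet are declared exceptional. Their contribution to (2) tends to $0$ with $\delta$.

Consider one of the other frames, with columns $w,u_2,\dots,u_p$, and put $h_j=|u_j|$. We may assume that $h_j\ge|w|$ for all $j$. For $p=2$ this holds because the marked column is always a shortest one, as we check below. For $p\ge3$, take $l\ne j$ and write $u_l=tu_j+z$ with $|z|\le\delta$. Some $2\times2$ minor of $(u_l,u_j)$ is a nonzero integer, so $1\le\delta h_j$. It suffices to take $\delta\le1/|w|$.

Define linear forms $a,h$ on the span of the frame by
$$a(w)=1,\quad a(u_j)=0,\qquad h(w)=0,\quad h(u_j)=h_j.$$

*Second step: adding $w$.* List the pairs $(j,i)$, with $2\le j\le p$ and $i\ge0$, in nondecreasing order of $t=(i+\frac12)/h_j$. When we reach $(j,i)$, the current frame has columns $w$ and $u_l+i_lw$, with $i_j=i$. Bisect it at $w$ and $u_j+iw$. Continue with the half that retains $w$, and set the other half aside.

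The ordering gives $|i_l-th_l|\le\frac12$ for all $l$, and $i+1-th_j=\frac12$. So every column $v$ of the frame set aside satisfies
$$|b(v)|\le\tfrac12,\qquad\text{where }b=a-th.$$
After $k$ steps, the frame retaining $w$ has norm $O(k)$ and relative measure $O(1/k)$. We stop at a large $k$ and declare that frame exceptional. Its contribution to (2) is as small as we wish.

*Third step: cancelling signs.* In a frame that was set aside, bisect as long as there are columns $v,v'$ with $b(v)>\frac14$ and $b(v')<-\frac14$. The new column has $|b|<\frac14$ and is never used again, so the process stops. In each final frame, every column is a sum of at most two of the columns present at the start of this step. The values of $b$ on the columns all lie in one of the intervals $[-\frac14,\frac12]$ and $[-\frac12,\frac14]$; call it $J$.

Mark a column $w'$ on which $h$ is smallest. For $p=2$ exactly one bisection takes place, and $w'$ is the column that was not replaced by the sum. It is then the shorter column, as required. This ends the round.

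We now estimate a new marked frame. On its columns, $h$ varies by a factor of at most $2K_{p-1}$. Also
$$|v|=h(v)(1+t|w|)+b(v)|w|,\qquad|b(v)|\,|w|\le h(v)/2.$$
So the heights vary by a factor of at most $6K_{p-1}=K_p$.

Let $x$ lie in its simplex and let $v$ be a column. Write
$$v-\frac{h(v)}{h(x)}x=\theta w+z,\qquad\theta=b(v)-h(v)\frac{b(x)}{h(x)},$$
with $z$ in the span of the $u_j$. The vector $z$ is a sum of at most two vectors $u_j-h_jy$, where $y\in\Delta(u_2,\dots,u_p)$. By (2.2), $|z|\le4\delta$.

The ratio $b(x)/h(x)$ is a weighted mean of the ratios $b/h$ on the columns. Hence $|\theta|\le\frac12+K_{p-1}\le2K_{p-1}$. For $v=w'$, both $b(v)$ and $h(v)b(x)/h(x)$ lie in $J$, since $h(w')$ is minimal and $0\in J$. In that case $|\theta|\le\frac34$. Thus
$$e(w',x)\le\tfrac34e(w,x)+4\delta,\qquad e(v,x)\le2K_{p-1}e(w,x)+4\delta.$$

Perform $s$ rounds, each on all the marked frames then present, always with $\delta\le\delta_0$. The final marked frames are declared regular. They satisfy
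$$\rho(U)\le2K_{p-1}\big((3/4)^{s-1}\|V\|+16\delta_0\big)+4\delta_0.$$
Choose $s$ and $\delta_0$ so that this is at most $\gamma$. Each round involves finitely many frames, so its parameters $\delta$ and $k$ can be chosen to contribute at most $\gamma/s$ to (2). ∎

*Proof of Theorem 1.2.* Any frame can be cut by bisections into frames on each of which a given integer linear form does not change sign (cf. [DC-P]). Indeed, while both signs occur, bisect at a column of largest value and a column of smallest value. In each half, either the range of the values decreases, or it stays the same and fewer columns attain its endpoints.

Apply this to the identity matrix and, in turn, to the forms
$$4n^2x_i-j(x_1+\dots+x_n),\qquad1\le i\le n,\quad0<j<4n^2.$$
The resulting simplices have diameter at most $1/(4n)$, and those contained in $R$ tile $R$. Apply Lemma 4.1 to each of the latter, and then Lemma 2.3. This gives an admissible set $\mathcal G$. Its matrices, like $P$, are products of elementary and permutation matrices.

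Let $\mathcal G_0$ consist of the pieces $G$ of regular frames $U$. Since $\|G\|\le\|U\|$, each column of $G$ is a sum of at most $K_n$ columns of $U$, counted with repetition. Hence $\rho(G)\le K_n\gamma$. Moreover $\beta,B\le2\cdot8^n\gamma$. For small $\gamma$ we get $\Lambda^->0$, and Proposition 3.1 applies. ∎

### §4.2. Codings of toral translations

We use the algorithm constructed for Theorem 1.1. To each $M\in\mathcal M$ attach a substitution $\sigma_M$ on $\{1,\dots,n\}$ such that $\sigma_M(j)$ contains the letter $i$ exactly $M_{ij}$ times. Take $\sigma_P(1)=1$ and $\sigma_P(j)=j1$ for $j\ge2$. Put
$$\varphi_k=\sigma_{M(x)}\circ\dots\circ\sigma_{M(T^{k-1}x)}.$$
Let $\mathcal L_x$ be the set of factors of the words $\varphi_k(j)$, and let $X_x$ be the associated subshift. No matrix in $\mathcal M$ has a zero row. So each word of $\mathcal L_x$ is, for every large $k$, a factor of some $\varphi_k(j)$.

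We need two published results.

**(A)** ([B-S-T2], Theorem 3.1.) Consider an algorithm with a substitution attached to each matrix as above. Let $\nu$ be an ergodic invariant probability measure with $\nu\circ T\ll\nu$ and $\lambda_1>0>\lambda_2$. Suppose there is a periodic point $x_0$ such that:

- the characteristic polynomial of its period matrix is the minimal polynomial of a Pisot number;
- $X_{x_0}$ has purely discrete spectrum;
- the images under $T^k$ of the cylinders of length $k$ containing $x_0$ have $\nu$-measure bounded away from $0$.

Then for $\nu$-almost every $x$, the subshift $X_x$ is a bounded natural coding of the minimal translation of $\mathbb T^d$ by $(x_1,\dots,x_d)$.

**(B)** ([Barge].) If a primitive nonperiodic substitution with Pisot inflation is injective on initial letters and constant on final letters, then its tiling flow has purely discrete spectrum. If its characteristic polynomial is irreducible, the same then holds for its subshift, by [C-S].

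*Proof of Theorem 1.3.* Fix a ball in the interior of $R$ on which no coordinate belongs to $\{0,1,\frac12,\frac13,\dots\}$. For large $Q$, Proposition 2.4 provides $G_0\in\mathcal G_0$ whose simplex lies in this ball. All entries of $G_0$ are then at least $2$. So we may choose $\sigma_{G_0}(j)$ to begin with $j$ and to end with $1$.

The Perron eigenvector $x_0\in\Delta$ of $G_0$ is interior to $\Delta(G_0)$, hence is fixed by $T$. Since $\rho(G_0)<1$, the other eigenvalues of $G_0$ have modulus less than $1$. They are nonzero, so the characteristic polynomial is irreducible, with a Pisot root. In particular $\sigma_{G_0}$ is nonperiodic, and (B) applies.

Every cylinder of length $k$ is mapped by $T^k$ onto a set of full measure, and $\nu$ is equivalent to $m$. So (A) gives a bounded natural coding for almost every $x$. This covers almost every translation: sorting the coordinates of a vector in $[0,1)^d$ and taking successive differences is an automorphism of $\mathbb T^d$ which brings the vector into the required simplex. It remains to prove (1) and (2) for almost every $x$.

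*Complexity.* Given $s\ge2$, let $k$ be the least index such that $|\varphi_k(j)|\ge s$ for all $j\ge2$. By Lemma 3.2,
$$\|M_k(x)\|\le H\|M_{k-1}(x)\|\le4Hs.$$
Suppose the expansion continues from step $k$ with the block $P^aG$. Every word $w\in\mathcal L_x$ of length $s$ is a factor of some $\varphi_k(u)$, where $u=\sigma_P^a(u')$ and $u'$ is a concatenation of words $\sigma_G(i)$. Each $\sigma_G(i)$ has length at most $H$, and contains a letter other than $1$ because $\Delta(G)\subset R$. Hence any factor $i1^tj$ of $u$ with $i,j\ne1$ has $a\le t\le a+2H$.

By the choice of $k$, a shortest factor of $u$ whose image covers the given occurrence of $w$ is either a letter $i$ or has the form $i1^tj$. There are three cases.

- If $i,j\ne1$, then $w$ is determined by $i$, $j$, $t$ and its starting position in $\varphi_k(i)$. This gives at most $d^2(2H+1)\cdot4Hs$ words.
- If $j=1$, or the factor is a single letter, then $w$ is a factor of $\varphi_k(i111\cdots)$ starting in $\varphi_k(i)$. This gives at most $n\cdot4Hs$ words.
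- If $i=1$, then $w$ is a factor of $\varphi_k(\cdots111j)$ ending in $\varphi_k(j)$. This gives at most $n\cdot4Hs$ words.

The total is linear in $s$, with a constant independent of $x$. This proves (1).

*Discrepancy.* Let $[u]\in\mathbb Z^n$ be the vector of letter counts of a word $u$. A prefix of $\varphi_k(j)$ is a concatenation containing, for each $i\le k$, at most $H$ images of letters under $\varphi_i$. By (3.2), for almost every $x$,
$$e([u],x)\le2H\sum_{i\ge0}\rho(M_i(x))<\infty\qquad(u\in\mathcal L_x).\tag{4.1}$$
We may assume that the corresponding bound holds for every $T^kx$, and that $G_0$ occurs infinitely often in the expansion of $x$.

Fix a word $w$. Choose $k$ with $M(T^{k-1}x)=G_0$ and $|\varphi_{k-1}(1)|\ge|w|$. All the words $\varphi_k(j)$ end with $\varphi_{k-1}(1)$. So in a concatenation of these words, the number of occurrences of $w$ ending in a given term $\varphi_k(j)$, other than the first term, depends only on $j$.

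Up to a bounded prefix and suffix, each $u\in\mathcal L_x$ equals $\varphi_k(u')$ with $u'\in\mathcal L_{T^kx}$. Thus the length of $u$ and the number of occurrences of $w$ in $u$ are fixed linear functions of $[u']$, up to bounded errors. By (4.1), $[u']$ stays within bounded distance of the line $\mathbb R\,T^kx$, on which the length function is nonzero. The two quantities are therefore proportional up to a bounded error. This proves (2). ∎
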